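\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Twists and the Inverse Mordell--Weil Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}
\maketitle

\begin{abstract}
By the Mordell--Weil theorem, the rational points of an abelian variety over a number field form a finitely generated group. The inverse Mordell--Weil problem asks which groups, and more generally which Galois modules, arise in this way over a given field.

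We settle the problem for groups: over every number field $K$, every finitely generated abelian group is isomorphic to $A(K)$ for some abelian variety $A/K$. We also settle it for finite modules: if $L/K$ is a finite Galois extension, then every finite $\Gal(L/K)$-module is isomorphic to $A(L)$ for some $A/K$. Both statements extend to finitely generated fields of characteristic zero.

The main step shows that every finite Galois module is the kernel of an isogeny onto an abelian variety with no nonzero $L$-point. Its proof uses descent on twists with controlled ramification, followed by restriction of scalars. Positive rank comes from a theorem of Koymans and Pagano, which rests on prime values of linear forms.
\end{abstract}

\section{Introduction}

The subject of this paper is a converse to the Mordell--Weil theorem. The problem and its background come first, then the results, and then the two constructions behind them.

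\subsection{The Inverse Mordell--Weil Problem}
Let $L/K$ be a finite Galois extension of number fields with group $G$. If $A$ is an abelian variety over $K$, then $A(L)$ is a finitely generated $\ZZ[G]$-module. We call a $G$-module \emph{realizable} if it is isomorphic to $A(L)$ for some such $A$.

\begin{problem}\label{prob}
Given $K$, is every finitely generated abelian group of the form $A(K)$? Given $L/K$, which finitely generated $G$-modules are realizable?
\end{problem}

The field is fixed in advance and the dimension is free. One cannot confine oneself to elliptic curves, whose torsion over $K$ is bounded by the theorems of Mazur \cite{Mazur} and Merel \cite{Merel}. Three approaches in the literature bear on Problem~\ref{prob}:
{\renewcommand{\theenumi}{\Roman{enumi}}
\begin{enumerate}
\item\label{app:points} Explicit construction of points; see \cite{ImLarsen,Rohrlich,Suresh}.
\item\label{app:twists} Descent in families of twists; see \cite{KMR,MR10,MR18}.
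\item\label{app:primes} Descent combined with prime values of linear forms; see \cite{ABHS,KP,Zywina1,Zywina2}.
\end{enumerate}}

Approach~\ref{app:points} bounds the Mordell--Weil group from below. For example, Rohrlich \cite[Proposition~17]{Rohrlich} finds any rational Artin representation inside the points of a twisted power of an elliptic curve. Im and Larsen \cite{ImLarsen} and Suresh \cite{Suresh} look for such representations in varieties of smaller dimension. Likewise, every finite Galois module embeds in a restriction of scalars of an abelian variety; Florence \cite{Florence} uses embeddings of this kind. Such an embedding says nothing about the remaining points.

Approach~\ref{app:twists} gives bounds from above. Mazur and Rubin \cite{MR10} construct elliptic curves with trivial Mordell--Weil group over every number field. In \cite{MR18} they show, under mild hypotheses, that a simple abelian variety gains no point in infinitely many cyclic extensions of degree $p^k$, for $p$ in a set of positive density that depends on the variety.

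Approach~\ref{app:primes} gives both bounds at once. It relies on Kai's extension \cite{Kai} of the Green--Tao--Ziegler theorem to number fields. With it, Koymans and Pagano \cite{KP} and Zywina \cite{Zywina1} find elliptic curves of rank one over every number field, and Zywina \cite{Zywina2} reaches every rank up to $4$. By taking products, every rank occurs for abelian varieties. These constructions come with torsion, however. The curves in \cite{KP} have full rational $2$-torsion, and every curve isogenous to one of them has a rational point of order $2$. Thus they do not realize the group $\ZZ$.

The analogous problem over finite fields has been solved for the smallest fields. Building on Howe and Kedlaya \cite{HK} and on \cite{BCLPS}, Marseglia and Springer \cite{MS} realize every finite abelian group over $\FF_2$, $\FF_3$ and $\FF_5$. We know of no corresponding theorem for number fields in the literature.

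Our approach separates the torsion from the rank. We construct isogenies with an arbitrary kernel whose target has no nonzero point, and we use them to enlarge a Mordell--Weil group by an exactly prescribed finite amount.

\subsection{Main Results}
The first question in Problem~\ref{prob} has a positive answer. For every number field $K$,
\begin{equation}\label{res:groups}
\text{every finitely generated abelian group is isomorphic to some } A(K).
\end{equation}
Now let $L/K$ be any finite Galois extension of number fields, with group $G$. We prove that
\begin{equation}\label{res:finite}
\text{every finite $G$-module is realizable.}
\end{equation}
No relation is assumed between the order of the module, the order of $G$ and the roots of unity in $L$. Both statements are cases of the following one, in which $M$ is a finitely generated $G$-module and $r\geq 0$:
\begin{equation}\label{res:free}
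M\otimes\QQ\cong\QQ[G]^r \quad\Longrightarrow\quad M \text{ is realizable.}
\end{equation}

For other modules, we show that neither the torsion nor the integral structure is an obstacle. If $\Gamma$ is a torsion-free realizable module, then
\begin{equation}\label{res:lattice}
M\otimes\QQ\cong\Gamma\otimes\QQ \quad\Longrightarrow\quad M \text{ is realizable.}
\end{equation}
Consequently a single test module, $\ZZ$ with the trivial action, decides whether all modules occur:
\begin{equation}\label{res:test}
\ZZ \text{ is realizable} \iff \text{every finitely generated $G$-module is realizable.}
\end{equation}

We do not classify the realizable modules of positive rank, and some restriction on them is to be expected. For instance, every place of $\QQ$ lies below an even number of places of $L=\QQ(\sqrt{-1},\sqrt{17})$. Hence every abelian variety over $\QQ$ has root number $1$ over $L$, and the parity conjecture excludes modules of odd rank; we know this phenomenon from the work of T.~and V.~Dokchitser \cite{DD}. We also make no claim that our varieties are simple or principally polarized.

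The results are not confined to number fields. Statements \eqref{res:groups}--\eqref{res:test} hold for every finitely generated field $K$ of characteristic zero, and \eqref{res:finite} holds for every infinite finitely generated field $K$. We prove them in this generality.

\subsection{Methods}
We write $\bar K$ for a separable closure of a field $K$ and $G_K=\Gal(\bar K/K)$. Galois modules are discrete, and we identify finite ones with finite \'etale commutative group schemes. Such a module is \emph{constant} if the action is trivial. The main tool is the following.

\begin{theorem}\label{thm:isogeny}
Let $L/K$ be a finite extension of number fields and let $W$ be a finite $G_K$-module. There is an isogeny $D'\to D$ of abelian varieties over $K$ whose kernel is isomorphic to $W$ and such that $D(L)=0$.
\end{theorem}

Two things have to be removed from $D(L)$. The rank is removed by descent. The torsion is a separate matter, because dividing an abelian variety by its rational torsion may create new rational torsion. We prevent this with a prime at which the variety is as ramified as possible, and at whose conjugates it has good reduction. The next theorem supplies both ingredients.

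\begin{theorem}\label{thm:twist}
Let $p$ be a prime number and $k\geq1$. There is a number field $K_{p,k}$ with the following property. For every number field $F\supseteq K_{p,k}$ there are an abelian variety $B/F$ and a prime $\fq$ of $F$, above a prime number $q\neq p$, such that:
\begin{enumerate}
\item[(a)] $B(F)\cong\ZZ/p^k\ZZ$;
\item[(b)] $F_\fq=\QQ_q$, and $B$ has good reduction at the other primes above $q$;
\item[(c)] every point of $B[p^\infty]$ that is fixed by an inertia group at $\fq$ lies in $B(F)$.
\end{enumerate}
\end{theorem}

The variety $B$ is a twist of a variety glued from $k$ pieces with complex multiplication. We lower the Selmer groups of the pieces one prime at a time, by the method of Mazur and Rubin \cite{MR10,MR18}. As in \cite{KMR,KP}, we first choose local twists and only at the end realize them by a global one.

\section{Proof that Theorem~\ref{thm:twist} implies Theorem~\ref{thm:isogeny}}

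Let $F/L$ be a finite Galois extension of fields and $B/F$ an abelian variety. The restriction of scalars $A=\Res_{F/L}B$ is an abelian variety over $L$, and its points form the induced module
\begin{equation}\label{eq:induced}
A(\bar L)=\{f\colon G_L\to B(\bar L) \mid f(hx)=hf(x)\text{ for } h\in G_F\},\quad (gf)(x)=f(xg).
\end{equation}
Thus $A(L)$ consists of the constant functions with value in $B(F)$, and
\begin{equation}\label{eq:respoints}
A(F)\cong\ZZ[\Gal(F/L)]\otimes B(F),
\end{equation}
where $\Gal(F/L)$ acts on the first factor.

\begin{lemma}\label{lem:cyclic}
Let $L\supseteq K_{p,k}$ be a number field. There is an isogeny $A\to E$ over $L$ with constant kernel $\ZZ/p^k\ZZ$ and with $E(L)=0$.
\end{lemma}

\begin{proof}
Choose a cyclic extension $F/L$ of prime degree different from $p$, and let $B$ and $\fq$ be given by Theorem~\ref{thm:twist}. Put
\[
A=\Res_{F/L}B,\qquad T=A(L)=B(F),\qquad E=A/T.
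\]
By (a), $T$ is constant and cyclic of order $p^k$. The rank is invariant under isogeny, so $E(L)$ is finite.

Let $f\in A(\bar L)$ map into $E(L)$; we must show that $f\in T$. The point $f$ has finite order, and $c(g)=gf-f$ lies in $T$ for all $g\in G_L$. As $T$ is constant, $c\colon G_L\to T$ is a homomorphism. As $T$ is a $p$-group, the prime-to-$p$ component of $f$ is fixed by $G_L$, so it lies in $T$ and vanishes. Hence $f$ takes values in $B[p^\infty]$. By \eqref{eq:induced},
\begin{equation}\label{eq:cocycle}
c(h)=(xhx^{-1})f(x)-f(x),\qquad h\in G_F,\ x\in G_L.
\end{equation}

Let $I\leq G_F$ be an inertia group at $\fq$, and take $x\in G_L\smallsetminus G_F$. By (b), the decomposition group of $\fq$ in $F/L$ is trivial, so $xIx^{-1}$ is an inertia group at a prime $x\fq\neq\fq$ above $q$. There $B$ has good reduction, so $xIx^{-1}$ fixes $B[p^\infty]$. Thus \eqref{eq:cocycle} gives $c(I)=0$.

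Next apply \eqref{eq:cocycle} with $x=1$. It shows that $I$ fixes $f(1)$, so $f(1)\in B(F)$ by (c), and then it shows that $c(G_F)=0$. Therefore $c$ factors through $\Gal(F/L)$, whose order is prime to $p$. So $c=0$ and $f\in T$.
\end{proof}

\begin{lemma}\label{lem:induce}
Let $L/K$ be a finite Galois extension of fields with group $G$, and let $W$ be a finite $G$-module. Suppose that $E'\to E$ is an \'etale isogeny over $L$ with $E(L)=0$ and with constant kernel $T$, and that there is a surjection of groups $\pi\colon T\to W$. Then there is an \'etale isogeny $D'\to D$ over $K$ with kernel $W$ and $D(L)=0$.
\end{lemma}

\begin{proof}
Put $D=\Res_{L/K}E$. Then $D(L)=0$ by \eqref{eq:respoints}. The isogeny $\Res_{L/K}E'\to D$ has kernel $\ZZ[G]\otimes T$, and $g\otimes t\mapsto g\pi(t)$ maps this kernel $G$-equivariantly onto $W$. Let $D'$ be the quotient of $\Res_{L/K}E'$ by the kernel of the latter map.
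\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isogeny}]
Write $W\cong\bigoplus_i\ZZ/p_i^{k_i}\ZZ$ as a group. Enlarging $L$ only strengthens the assertion. So we may assume that $L/K$ is Galois, that $G_L$ acts trivially on $W$, and that $L$ contains all the fields $K_{p_i,k_i}$. The product of the isogenies given by Lemma~\ref{lem:cyclic} satisfies the hypotheses of Lemma~\ref{lem:induce}.
\end{proof}

\section{Twists}
\subsection{Preliminaries in Complex Multiplication}
Fix $p$ and $k$, and put $N=p^{k+1}$. The index $j$ always ranges over $2\leq j\leq k+1$. With $\Phi_n$ the $n$th cyclotomic polynomial, let
\[
\Phi=\prod_j\Phi_{p^j}=\frac{X^N-1}{X^p-1},\qquad R=\ZZ[X]/(\Phi),\qquad R_j=\ZZ[X]/(\Phi_{p^j}).
\]
We write $\xi$ for the class of $X$ in each of these rings, and $\lambda=\xi-1$. The ring $R$ has finite index in $\prod_jR_j$. Since $p^j\geq4$, each $R_j$ is the ring of integers of a CM field, and $\lambda$ generates its unique prime above $p$, which is totally ramified.

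A choice of a CM type for each $j$ makes
\[
J_j=(R_j\otimes\RR)/R_j\qquad\text{and}\qquad J=(R\otimes\RR)/R
\]
into complex abelian varieties with an action of $R$, and gives an $R$-linear isogeny $J\to\prod_jJ_j$. By the theory of complex multiplication, all of this is defined over a number field. For $0\neq a\in R_j$, the $R_j$-module $J_j[a]$ is isomorphic to $R_j/aR_j$. In particular, $J_j[\lambda]$ has order $p$, and we fix an identification $J_j[\lambda]=\FF_p$. The purpose of gluing the $J_j$ is that
\begin{equation}\label{eq:fixed}
J[\lambda]\cong R/\lambda R=\ZZ/\Phi(1)\ZZ=\ZZ/p^k\ZZ.
\end{equation}

Let $K_{p,k}$ be a number field that contains a primitive $N$th root of unity $\zeta$, and over which the varieties, the actions, the isogeny and all the points of $J[\lambda]$ and of the $J_j[p^2]$ are defined. Until the end of \S\ref{sec:proof}, $F$ is a number field containing $K_{p,k}$. It is totally imaginary.

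Let $F'$ be $F$ or one of its completions, and let $d\in F'^\times$. Define a homomorphism $i_d\colon G_{F'}\to\ZZ/N\ZZ$ by $\sigma(d^{1/N})=\zeta^{i_d(\sigma)}d^{1/N}$. The \emph{twist} $J^d$ is the abelian variety over $F'$ that has the same geometric points as $J$, with the Galois action
\[
\sigma*P=\xi^{i_d(\sigma)}\sigma(P).
\]
We define $J_j^d$ in the same way. The twists depend only on $d$ modulo $N$th powers. They carry an action of $R$ over $F'$, and $J^d$ is isogenous to $\prod_jJ_j^d$. Twisting does not change the kernel of $\lambda$, so $J^d[\lambda]=J[\lambda]$ and $J_j^d[\lambda]=\FF_p$ are constant.

\subsection{Local Conditions}
For a finite prime $v$ of $F$ and $d\in F_v^\times$, let $\cL_{j,v}(d)$ be the image of the injective Kummer map
\[
J_j^d(F_v)/\lambda J_j^d(F_v)\longrightarrow H^1(F_v,\FF_p)=\Hom(G_{F_v},\FF_p).
\]
Call $v$ \emph{good} if $v\nmid p$ and $J$, hence every $J_j$, has good reduction at $v$. For $v\nmid p$ the space $H^1(F_v,\FF_p)$ is a plane, because $\mu_p\subseteq F$, and the unramified characters form a line in it.

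\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}
\item[(a)] The dimension of $\cL_{j,v}(d)$ is $1$ if $v\nmid p$, and $1+\frac12[F_v:\QQ_p]$ if $v\mid p$.
\item[(b)] If $v$ is good and $p^j\mid v(d)$, then $\cL_{j,v}(d)$ is the unramified line.
\item[(c)] If $v$ is good and $d=\pi^{p^{j-1}}$ for a uniformizer $\pi$, then $\cL_{j,v}(d)$ is spanned by a ramified character.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=J_j^d(F_v)$ and $g=\dim J_j$. For $0\neq a\in R_j$ let $h(a)=\#(Y/aY)/\#Y[a]$. The function $h$ is multiplicative and equals $1$ on units. Since $pR_j=\lambda^{2g}R_j$, we get $h(p)=h(\lambda)^{2g}$. The group $Y$ has a subgroup of finite index isomorphic to $\mathcal{O}_{F_v}^g$ \cite[Lemma~I.3.3]{Milne}. So $h(p)$ is $1$ if $v\nmid p$, and $p^{g[F_v:\QQ_p]}$ if $v\mid p$. As $\#Y[\lambda]=p$, this gives (a).

In (b) the twisting character of $J_j^d$ is unramified, so $J_j^d$ has good reduction. Its Kummer classes are then unramified, and they fill the unramified line by (a).

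In (c) put $\eta=\xi^{p^{j-1}}$, a primitive $p$th root of unity in $R_j$. Then $\sigma*P=\eta^{i_\pi(\sigma)}\sigma(P)$. Let $Q$ generate the $R_j$-module $J_j[\lambda(\eta-1)]$. Both $\lambda$ and $\eta-1$ divide $p$, so $Q\in J_j[p^2]$ and $\sigma(Q)=Q$ for all $\sigma$. The point $\lambda Q$ is fixed by $\eta$, so it belongs to $Y$. Since $(\eta-1)^2Q=0$, its Kummer class is
\[
\sigma\longmapsto\sigma*Q-Q=(\eta^{i_\pi(\sigma)}-1)Q=i_\pi(\sigma)\,(\eta-1)Q.
\]
Here $(\eta-1)Q$ is a nonzero element of $J_j[\lambda]$. So this character cuts out the ramified extension $F_v(\pi^{1/p})$, and it spans $\cL_{j,v}(d)$ by (a).
\end{proof}

\subsection{Selmer Groups}
A \emph{local datum} is a family $\bfd=(d_v)_{v\in S}$ with $d_v\in F_v^\times$, where $S$ is a finite set of finite primes and all finite primes outside $S$ are good. It need not come from an element of $F^\times$. Let
\[
\Sel_j(\bfd)\subseteq H^1(F,\FF_p)=\Hom(G_F,\FF_p)
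\]
consist of the characters that are unramified outside $S$ and lie in $\cL_{j,v}(d_v)$ at every $v\in S$. Let $\Sel_j^*(\bfd)\subseteq H^1(F,\mu_p)=\Hom(G_F,\mu_p)$ be the dual Selmer group, defined by the orthogonal local conditions. Its elements are also unramified outside $S$.

For a prime $w\notin S$, let $\Sel_j(\bfd)^w$ be the group obtained by dropping the condition at $w$. Its dual Selmer group $\Sel_j^*(\bfd)_w$ consists of the elements of $\Sel_j^*(\bfd)$ that are trivial at $w$.

\begin{lemma}\label{lem:duality}
We have
\[
\dim\Sel_j(\bfd)=\dim\Sel_j^*(\bfd)\qquad\text{and}\qquad\dim\Sel_j(\bfd)^w=1+\dim\Sel_j^*(\bfd)_w.
\]
\end{lemma}

\begin{proof}
The modules $\FF_p$ and $\mu_p$ are constant. So for local conditions $\cL_v$ that are unramified almost everywhere, the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} reads
\[
\dim\Sel-\dim\Sel^*=\sum_v(\dim\cL_v-1),
\]
the sum running over all places. Each of the $\frac12[F:\QQ]$ complex places contributes $-1$. By Lemma~\ref{lem:local}(a), the primes above $p$ together contribute $\frac12[F:\QQ]$, and the other primes contribute $0$. Dropping the condition at $w$ adds $1$.
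\end{proof}

\begin{proposition}\label{prop:kill}
Every local datum extends to a local datum $\bfd$, on a larger set of primes, with $\Sel_j(\bfd)=0$ for all $j$.
\end{proposition}

\begin{proof}
Let $\bfd=(d_v)_{v\in S}$ be a datum, and let $j$ be the least index with $s=\dim\Sel_j(\bfd)>0$. It suffices to extend $\bfd$ so that $s$ decreases and the groups of smaller index do not change. Indeed, repeating this step makes the groups vanish one after the other.

By Lemma~\ref{lem:duality} there are nontrivial characters $\alpha\in\Sel_j(\bfd)$ and $\beta\in\Sel_j^*(\bfd)$. A group is never the union of two proper subgroups, so some element of $G_F$ lies outside both kernels. By Chebotarev's theorem there is a prime $w\notin S$ at whose Frobenius element both $\alpha$ and $\beta$ are nontrivial. Then $\dim\Sel_j^*(\bfd)_w=s-1$. By Lemma~\ref{lem:duality} again, $\dim\Sel_j(\bfd)^w=s$, that is,
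\begin{equation}\label{eq:nonew}
\Sel_j(\bfd)^w=\Sel_j(\bfd).
\end{equation}

Let $\bfd'$ extend $\bfd$ by $d_w=\pi^{p^{j-1}}$, where $\pi$ is a uniformizer at $w$. For $i<j$, Lemma~\ref{lem:local}(b) gives $\Sel_i(\bfd')=\Sel_i(\bfd)$. By \eqref{eq:nonew}, $\Sel_j(\bfd')\subseteq\Sel_j(\bfd)$. The inclusion is strict: at $w$ the character $\alpha$ is nonzero and unramified, so it does not lie in $\cL_{j,w}(d_w)$, by Lemma~\ref{lem:local}(c).
\end{proof}

\section{Proof of Theorem~\ref{thm:twist}}\label{sec:proof}

Choose a good prime $\fr$. By Proposition~\ref{prop:kill} there is a local datum $\bfd=(d_v)_{v\in S}$ such that $\fr\in S$, the element $d_\fr$ is a uniformizer, and $\Sel_j(\bfd)=0$ for all $j$. By Lemma~\ref{lem:duality}, also $\Sel_j^*(\bfd)=0$.

We realize $\bfd$ globally at the cost of one more ramified prime. By weak approximation there is $d_0\in F^\times$ such that $d_0/d_v$ is an $N$th power in $F_v$ for all $v\in S$. Let $\mathfrak a$ be the part of the fractional ideal $(d_0)$ that is prime to $S$. Choose a modulus $\mathfrak m$ with support $S$ such that elements congruent to $1$ modulo $\mathfrak m$ are $N$th powers at all $v\in S$. The ray class of $\mathfrak a$ modulo $\mathfrak m$ contains a set of primes of positive density. Hence it contains a prime $\fq$ with $F_\fq=\QQ_q$, where $q$ lies below no prime of $S$. Write $\fq=x\mathfrak a$ with $x\equiv1\pmod{\mathfrak m}$, and put
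\[
d=xd_0,\qquad B=J^d.
\]
Then $d/d_v$ is an $N$th power for all $v\in S$, the element $d$ is a uniformizer at $\fq$, and it is a unit outside $S\cup\{\fq\}$. So $B$ has good reduction outside $S\cup\{\fq\}$, which gives (b).

By Lemma~\ref{lem:local}(b), the Kummer map embeds $J_j^d(F)/\lambda J_j^d(F)$ in $\Sel_j(\bfd)^\fq$. The latter has dimension $1$ by Lemma~\ref{lem:duality}. On the other hand, $J_j^d(F)$ is a finitely generated module over the Dedekind ring $R_j$, and it has nonzero $\lambda$-torsion. Therefore
\[
1\geq\dim J_j^d(F)/\lambda J_j^d(F)\geq1+\operatorname{rank}_{R_j}J_j^d(F).
\]
So every $J_j^d(F)$ is finite, and hence $B(F)$ is finite.

Let $v\in\{\fq,\fr\}$ and let $I$ be an inertia group at $v$. As $v(d)\equiv1\pmod N$, we have $i_d(I)=\ZZ/N\ZZ$. If $\ell$ is a prime number with $v\nmid\ell$, then $I$ acts trivially on $J[\ell^\infty]$, so it acts on $B[\ell^\infty]$ through all the powers of $\xi$. Thus
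\[
B[\ell^\infty]^I\subseteq J[\lambda]\subseteq B(F).
\]
For $v=\fq$ and $\ell=p$ this is (c). Since $\fq$ and $\fr$ have different residue characteristics, one of them is available for every $\ell$. Hence the finite group $B(F)$ equals $J[\lambda]$, and (a) follows from \eqref{eq:fixed}. \qed

\section{Rank One without Torsion}

In this section we realize the group $\ZZ$. We start from an elliptic curve of rank one over a cubic extension, chosen so that it differs essentially from its conjugates.

Let $F$ be a number field and let
\[
E\colon\ y^2=(x-a_1)(x-a_2)(x-a_3),\qquad a_1,a_2,a_3\in\mathcal O_F,
\]
be an elliptic curve. Following \cite[Definition~1.2]{KP}, call $E$ \emph{$3$-generic} if, whenever $\{h,i,j\}=\{1,2,3\}$, there are at least three principal prime ideals $(\pi)$ with these properties:
\begin{itemize}
\item $\pi$ is totally positive, $\pi\equiv1\pmod 8$, and $\#(\mathcal O_F/\pi)>5$;
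\item $\pi$ divides $a_i-a_j$ to odd order, and $a_h-a_i$ is a nonzero square modulo $\pi$.
\end{itemize}
In this section $E^t$ denotes the quadratic twist of $E$ by $t$.

\begin{theorem}[{Koymans--Pagano \cite[Theorem~1.3 and Lemma~2.1]{KP}}]\label{thm:KP}
If $E$ is $3$-generic, then $E^t(F)$ has rank $1$ for infinitely many $t\in F^\times/F^{\times2}$. For all but finitely many $t$, the torsion subgroup of $E^t(F)$ is $E^t[2]$.
\end{theorem}

\begin{proposition}\label{prop:Z}
Over every number field $K$ there are infinitely many pairwise non-isogenous $K$-simple abelian threefolds $B$ with $B(K)\cong\ZZ$.
\end{proposition}

\begin{proof}
Choose a cyclic cubic extension $F/K$ and a prime $v\nmid6$ of $K$ that splits in $F$ as $\fq_1\fq_2\fq_3$. Choose nine prime elements $\pi$ of $F$ that generate distinct ideals prime to $v$ and satisfy the first of the two conditions above. Assign three of them to each $h\in\{1,2,3\}$. By the Chinese remainder theorem there are $a_1,a_2,a_3\in\mathcal O_F$ such that
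\begin{align*}
(a_i,a_j,a_h)&\equiv(0,\pi,1)\pmod{\pi^2}&&\text{if $\pi$ is assigned to $h$,}\\
(a_1,a_2,a_3)&\equiv(0,0,1)\pmod{\fq_1},\\
(a_1,a_2,a_3)&\equiv(0,1,2)\pmod{\fq_2\fq_3},
\end{align*}
where $i<j$ are the indices other than $h$. The resulting curve $E$ is $3$-generic. It has multiplicative reduction at $\fq_1$ and good reduction at $\fq_2$ and $\fq_3$. By Theorem~\ref{thm:KP} there is $t$ such that $A=\Res_{F/K}E^t$ satisfies
\[
A(K)=E^t(F)\cong\ZZ\oplus(\ZZ/2\ZZ)^2.
\]

Let $V$ be the rational $2$-adic Tate module of $A$. As a representation of $G_F$ it is the direct sum of the three conjugates of the rational Tate module of $E^t$, and $G_K$ permutes the summands transitively. The $j$-invariant of $E^t$ is not integral, so $E^t$ has no complex multiplication and each summand is irreducible \cite[IV.2.1]{Serre}. On each summand, inertia has infinite image at exactly one of $\fq_1,\fq_2,\fq_3$, and this prime is different for different summands. So the summands are pairwise non-isomorphic, and every $G_F$-stable subspace is a sum of some of them. It follows that $V$ is irreducible under $G_K$. Moreover, the image of $G_K$ in $\mathrm{GL}(V)$ is not a pro-$2$ group, since it permutes three subspaces transitively.

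Put $A_0=A$ and $A_{n+1}=A_n/A_n(K)[2]$. Let $U_n$ be the kernel of $A\to A_n$, and $U=\bigcup_nU_n\subseteq A[2^\infty]$. Each $U_n$ is a $2$-group with a filtration whose quotients are constant, so $G_K$ acts on $U$ through a pro-$2$ group. If $U$ were infinite, its rational Tate module would be a nonzero subrepresentation of $V$ with pro-$2$ image, and we have just excluded this. So $U_{n+1}=U_n$ for some $n$, which means that $B=A_n$ has no rational point of order $2$. An isogeny of $2$-power degree preserves the rank and the odd torsion. Hence $B(K)\cong\ZZ$.

The threefold $B$ is $K$-simple because $V$ is irreducible. It has bad reduction at $v$, so varying $v$ gives infinitely many isogeny classes.
\end{proof}

\section{Finitely Generated Fields}

We now extend Theorem~\ref{thm:isogeny} and Proposition~\ref{prop:Z} to fields that are transcendental over the prime field. No further descent is needed. We use the following property of the Albanese variety \cite[Chapter~II, \S3]{Lang}. If $F$ is a finitely generated regular extension of a perfect field $\kappa$, there is an abelian variety $\Alb(F)$ over $\kappa$ such that, for every abelian variety $C/\kappa$,
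\begin{equation}\label{eq:alb}
\Hom_\kappa(\Alb(F),C)=0\quad\Longrightarrow\quad C(F)=C(\kappa).
\end{equation}

\begin{proposition}\label{prop:fg}
Let $K$ be an infinite finitely generated field.
\begin{enumerate}
\item[(a)] For every finite separable extension $L/K$ and every finite $G_K$-module $W$ there is an \'etale isogeny $D'\to D$ over $K$ with kernel $W$ and $D(L)=0$.
\item[(b)] If $K$ has characteristic zero, there is an abelian variety $B/K$ with $B(K)\cong\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Theorem~\ref{thm:isogeny} we may assume that $K$ is transcendental over its prime field $\kappa$. We may also assume that $L/K$ is Galois and that $G_L$ acts trivially on $W$. Let $n\geq3$ annihilate $W$.

The field $L\bar\kappa$ is Hilbertian \cite[Chapter~13]{FJ}, so it has a Galois extension $\tilde F$ with group $S_n$. There are infinitely many isogeny classes of elliptic curves over $\bar\kappa$, and in positive characteristic infinitely many of them are ordinary. So there is an elliptic curve $C/\bar\kappa$ that has a point of order $n$ and is not a quotient of $\Alb(\tilde F)$. By \eqref{eq:alb}, $C(\tilde F)=C(\bar\kappa)$.

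Replace $L$ by its compositum with a large finite Galois extension of $\kappa$. Then $C$ and the points of $C[n](\bar\kappa)$ are defined over $L\cap\bar\kappa$, and $\tilde F=F\bar\kappa$ for an $S_n$-extension $F/L$ that is linearly disjoint from $L\bar\kappa$. In particular, $S_n$ acts trivially on $C(F)=C(L\cap\bar\kappa)$.

Let $P$ be the twist of $C^n$ over $L$ by the permutation action of $\Gal(F/L)$, and let $E$ be its quotient by the diagonal. Then
\[
E(L)=\bigl(C(F)^n/C(F)\bigr)^{S_n}=0.
\]
Indeed, if a transposition changes $(c_1,\ldots,c_n)$ by a diagonal element, then this element is $0$, because some coordinate does not move; so all the $c_i$ are equal. The kernel of the sum map $P\to C$ is an abelian variety, and it maps onto $E$ with kernel $C[n]$. Dividing it by the identity component of $C[n]$ gives an \'etale isogeny $E'\to E$ with constant kernel $C[n](\bar\kappa)$. This kernel has $\ZZ/n\ZZ$ as a quotient, so Lemma~\ref{lem:induce} applies to a power of $E'\to E$.

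(b) Let $K_0$ be the algebraic closure of $\QQ$ in $K$; it is a number field. Proposition~\ref{prop:Z} gives a simple $B/K_0$ with $B(K_0)\cong\ZZ$ that is not an isogeny factor of $\Alb(K)$. By \eqref{eq:alb}, $B(K)=B(K_0)$.
\end{proof}

\section{The Inverse Mordell--Weil Problem}

It remains to deduce \eqref{res:groups}--\eqref{res:test}. Let $K$ be an infinite finitely generated field and $L/K$ a finite Galois extension with group $G$.

\begin{proof}[Proof of \eqref{res:finite}]
Let $M$ be a finite $G$-module. By Proposition~\ref{prop:fg}(a) there is an isogeny $D'\to D$ with kernel $M$ and $D(L)=0$. The exact sequence $0\to M\to D'(L)\to D(L)$ gives $D'(L)\cong M$.
\end{proof}

From now on $K$ has characteristic zero. The next proposition is the step that enlarges a Mordell--Weil group.

\begin{proposition}\label{prop:enlarge}
Let $M$ be a $G$-module with a realizable submodule $\Gamma$ of finite index. Then $M$ is realizable.
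\end{proposition}

\begin{proof}
Identify $\Gamma$ with $B(L)$ for an abelian variety $B/K$, and form the $G_K$-module
\[
H=\bigl(B(\bar K)\oplus M\bigr)/\{(\gamma,-\gamma):\gamma\in\Gamma\}.
\]
It contains $B(\bar K)$ and $M$, which have sum $H$ and intersection $\Gamma$. If $b+m\in H$ is fixed by $G_L$, with $b\in B(\bar K)$ and $m\in M$, then so is $b$, and thus $b\in\Gamma$. Hence
\begin{equation}\label{eq:H}
H^{G_L}=M.
\end{equation}

Let $n\geq1$ annihilate $H/B(\bar K)\cong M/\Gamma$, and put $W=H[n]$. We have $W\cap B(\bar K)=B[n]$, so $W$ is a finite $G_K$-module. For $h\in H$, the element $nh$ lies in the divisible group $B(\bar K)$. So $nh=nb$ for some $b\in B(\bar K)$, and $h-b\in W$. Therefore $H=B(\bar K)+W$, that is,
\begin{equation}\label{eq:HW}
H\cong\bigl(B(\bar K)\oplus W\bigr)/\Delta,\qquad\Delta=\{(b,-b):b\in B[n]\}.
\end{equation}

By Proposition~\ref{prop:fg}(a) there is an isogeny $D'\to D$ over $K$ with kernel $W$ and $D(L)=0$. We regard $\Delta$ as a finite $G_K$-stable subgroup of $B\times D'$ and put
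\[
A=(B\times D')/\Delta.
\]
The second projection induces a homomorphism $A\to D$. By \eqref{eq:HW} it gives an exact sequence of $G_K$-modules
\[
0\longrightarrow H\longrightarrow A(\bar K)\longrightarrow D(\bar K).
\]
Taking $G_L$-invariants and using \eqref{eq:H}, we obtain $A(L)\cong M$.
\end{proof}

\begin{proof}[Proof of \eqref{res:lattice}]
As $\Gamma$ and $M$ are finitely generated,
\[
\Hom_G(\Gamma,M)\otimes\QQ=\Hom_G(\Gamma\otimes\QQ,M\otimes\QQ).
\]
So some $G$-homomorphism $\Gamma\to M$ becomes an isomorphism after tensoring with $\QQ$. It has finite cokernel, and it is injective because $\Gamma$ is torsion-free. Proposition~\ref{prop:enlarge} applies.
\end{proof}

\begin{proof}[Proof of \eqref{res:free} and \eqref{res:groups}]
By Proposition~\ref{prop:fg}(b), applied to $L$, there is $B/L$ with $B(L)\cong\ZZ$. By \eqref{eq:respoints}, the variety $(\Res_{L/K}B)^r$ realizes $\ZZ[G]^r$. So \eqref{res:free} follows from \eqref{res:lattice}. For $L=K$ every finitely generated group satisfies the hypothesis of \eqref{res:free}, which gives \eqref{res:groups}.
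\end{proof}

\begin{proof}[Proof of \eqref{res:test}]
Suppose that $B(L)\cong\ZZ$ with the trivial action, and let $M$ be a finitely generated $G$-module. Let $\Gamma\cong\ZZ^n$ be the quotient of $M$ by its torsion. As in \cite{Rohrlich}, twist $B^n$ by the homomorphism $G\to\mathrm{GL}_n(\ZZ)\to\operatorname{Aut}(B^n)$ defined by $\Gamma$. The group of $L$-points of the twist is $\Gamma\otimes B(L)\cong\Gamma$. By \eqref{res:lattice}, $M$ is realizable. The converse is immediate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho, and A.~Shnidman. Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field. arXiv:2501.18774.

\bibitem{BCLPS} R.~van Bommel, E.~Costa, W.~Li, B.~Poonen, and A.~Smith. Abelian varieties of prescribed order over finite fields. arXiv:2106.13651.

\bibitem{DD} T.~Dokchitser and V.~Dokchitser. A note on the Mordell--Weil rank modulo $n$. \emph{J. Number Theory} 131 (2011).

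\bibitem{Florence} M.~Florence. Realisation of abelian varieties as automorphism groups. arXiv:2102.02581.

\bibitem{FJ} M.~D. Fried and M.~Jarden. \emph{Field Arithmetic}. Third edition, Springer, 2008.

\bibitem{HK} E.~W. Howe and K.~S. Kedlaya. Every positive integer is the order of an ordinary abelian variety over $\FF_2$. \emph{Res. Number Theory} 7 (2021).

\bibitem{ImLarsen} B.-H. Im and M.~Larsen. Realizing rational representations in Mordell--Weil groups. arXiv:math/0401209.

\bibitem{Kai} W.~Kai. Linear patterns of prime elements in number fields. arXiv:2306.16983.

\bibitem{KMR} Z.~Klagsbrun, B.~Mazur, and K.~Rubin. A Markov model for Selmer ranks in families of twists. \emph{Compos. Math.} 150 (2014).

\bibitem{KP} P.~Koymans and C.~Pagano. Elliptic curves of rank one over number fields. arXiv:2505.16910.

\bibitem{Lang} S.~Lang. \emph{Abelian Varieties}. Interscience, 1959.

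\bibitem{MS} S.~Marseglia and C.~Springer. Every finite abelian group is the group of rational points of an ordinary abelian variety over $\FF_2$, $\FF_3$ and $\FF_5$. arXiv:2105.08125.

\bibitem{Mazur} B.~Mazur. Modular curves and the Eisenstein ideal. \emph{Publ. Math. IH\'ES} 47 (1977).

\bibitem{MR10} B.~Mazur and K.~Rubin. Ranks of twists of elliptic curves and Hilbert's tenth problem. \emph{Invent. Math.} 181 (2010).

\bibitem{MR18} B.~Mazur and K.~Rubin. Diophantine stability. With an appendix by M.~Larsen. \emph{Amer. J. Math.} 140 (2018).

\bibitem{Merel} L.~Merel. Bornes pour la torsion des courbes elliptiques sur les corps de nombres. \emph{Invent. Math.} 124 (1996).

\bibitem{Milne} J.~S. Milne. \emph{Arithmetic Duality Theorems}. Second edition, BookSurge, 2006.

\bibitem{NSW} J.~Neukirch, A.~Schmidt, and K.~Wingberg. \emph{Cohomology of Number Fields}. Second edition, Springer, 2008.

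\bibitem{Rohrlich} D.~E. Rohrlich. Galois theory, elliptic curves, and root numbers. \emph{Compos. Math.} 100 (1996).

\bibitem{Serre} J.-P. Serre. \emph{Abelian $\ell$-adic Representations and Elliptic Curves}. Benjamin, 1968.

\bibitem{Suresh} A.~Suresh. Realizing Galois representations in abelian varieties by specialization. arXiv:2206.09778.

\bibitem{Zywina1} D.~Zywina. Rank one elliptic curves and rank stability. Preprint, 2025.

\bibitem{Zywina2} D.~Zywina. On the infinitude of elliptic curves over a number field with prescribed small rank. arXiv:2602.10865.

\end{thebibliography}

\end{document}
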